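# Order of weak foci of a polynomial vector field in the plane

Claude

*Autonomous unpublished manuscript*

Let $\xi=\xi_1\,\partial/\partial x+\xi_2\,\partial/\partial y$ be a polynomial vector field in $\mathbf C^2$ of degree at most $n$, where $n\ge3$. Call a singular point of $\xi$ *neutral* if the linear part there has zero trace and nonzero determinant. Its *order* is the index of its first nonzero focal value. The point is a *weak focus* if the order is finite, and a *center* otherwise. At a real weak focus of order $m$ with imaginary eigenvalues, the displacement function of the return map has a zero of multiplicity $2m+1$.

Hilbert's basis theorem shows that the order of a weak focus is bounded in terms of $n$, but it gives no value for the bound. Finding one is the effective form of Poincaré's center problem. Bautin [1] showed that the bound is $3$ for quadratic fields, and center criteria are known for equations of Liénard type [4]. For cubic fields, a weak focus of order $13$ is constructed in [12]. Gabrielov [5] bounded the multiplicity of a polynomial on a trajectory of a polynomial vector field, and bounds of this kind now exist for zeros in compact domains [2, 3]. They do not apply directly to a return map, which is not known to satisfy an algebraic differential equation.

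We give an explicit number $B(n)$ such that at most $(n-2)(n-3)/2$ weak foci of $\xi$ have order greater than $B(n)$. More precisely, the number of exceptions is at most the dimension of the space of polynomials of degree at most $n-4$ that vanish at the centers of $\xi$ (Theorem 1). No genericity assumption is made.

Suppose that the other neutral points of high order lie on no curve of degree $n-4$. Then we reduce the question to Gabrielov's theorem and obtain the bound $n^{O(n^2)}$ (Theorem 2). In particular, an explicit number of focal values decides whether two given singular points of a quartic field are both centers (Theorem 3).

These results fall short of the full effective center problem. For $n=3$ there are no exceptions, but for $n\ge4$ the order of an exceptional focus is not bounded here.

The proofs use unfoldings of foliations, in the sense of Gómez-Mont [6] and Mattei [9]. A weak focus of high order can be unfolded to high order, as if it were a Morse critical point with a moving critical value. We construct this unfolding by the Godbillon–Vey recursion, as in Malgrange [8]. Gluing the local unfoldings on the projective plane imposes at most $(n-2)(n-3)/2$ equations, by the standard count of obstructions (compare [10]). With more points than equations, we find a long Artinian subscheme of the scheme defined by the focal values, and Bézout's theorem limits its length. The final descent on dimension follows Novikov and Yakovenko [11].

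**Definition 1.** Put $u=xy$. We write $O(r)$ for a function or a form whose coefficients vanish to order at least $r$ at $x=y=0$. At a neutral point, the form $\omega=\xi_1dy-\xi_2dx$ equals $du+O(2)$ in suitable affine coordinates.

Let $\omega=du+O(2)$ be any formal 1-form with coefficients in a $\mathbf C$-algebra $A$. Since
$$d(x^ay^b)\wedge du=(a-b)x^ay^b\,dx\wedge dy,\tag{1}$$
there is a unique series $F=u+O(3)$, containing no monomial $u^j$ with $j\ge2$, such that
$$dF\wedge\omega=\sum_{m\ge1}g_m(\omega)\,u^{m+1}dx\wedge dy.\tag{2}$$
The elements $g_m(\omega)\in A$ are the *focal values*. Solving (2) degree by degree shows that $g_m$ is a polynomial of degree at most $2m$ in the Taylor coefficients of $\omega$. A center has order $\infty$.

**Proposition 1.** [5, Theorem 3]. *Let $\gamma$ be a trajectory, through a nonsingular point, of a polynomial vector field of degree at most $q\ge1$ in $\mathbf C^N$. Let $P$ be a polynomial of degree at most $p\ge N-1$, with $P|_\gamma\not\equiv0$. Then the multiplicity of $P|_\gamma$ at that point is at most*
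$$2^{2N-1}\sum_{i=1}^N[p+(i-1)(q-1)]^{2N}.$$

**Proposition 2.** [7, Chapter 5, §4]. *Let a section of a rank two bundle $\mathcal E$ on a smooth projective surface $X$ have a finite zero scheme $Z$, and let $p$ be a reduced point of $Z$. A section of $K_X\otimes\det\mathcal E$ that vanishes on the scheme $Z\setminus\{p\}$ also vanishes at $p$.*

This is the Cayley–Bacharach consequence of the residue theorem for vector bundles.

**Theorem 1.** *Let $\xi$ have degree at most $n\ge3$, and put*
$$B(n)=(4n+12)^{(2n)^{8n^2}}.$$
*The number of weak foci of $\xi$ of order greater than $B(n)$ is at most the dimension of the space of polynomials of degree at most $n-4$ vanishing at all centers of $\xi$. In particular, it is at most $(n-2)(n-3)/2$.*

The proof needs two local lemmas and three lemmas on the projective plane. We repeatedly use the following division property of a germ $\omega=du+O(2)$, whose two coefficients generate the maximal ideal. Every 2-form that is $O(r)$, with $r\ge1$, equals $\omega\wedge\theta$ for some $\theta=O(r-1)$. Moreover, $\omega\wedge\theta=0$ only if $\theta$ is a multiple of $\omega$.

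**Lemma 1.** *Let $\omega=du+O(2)$ have coefficients in $A$, and let $m\ge1$.*

*(i) We have $g_1=\dots=g_{m-1}=0$ if and only if $d\Phi\wedge\omega=O(2m+2)$ for some $\Phi=u+O(3)$. In this case $g_m$ is the coefficient of $u^{m+1}dx\wedge dy$ in $d\Phi\wedge\omega$.*

*(ii) Let $\omega'=h\,\psi^*\omega=du+O(2)$, where $h$ is a unit and $\psi$ is a change of coordinates fixing the origin. If $g_1,\dots,g_{m-1}$ vanish for $\omega$, they vanish for $\omega'$, and $g_m(\omega')$ is a unit multiple of $g_m(\omega)$.*

**Proof.** In one direction of (i), take $\Phi=F$. Conversely, replace $\Phi$ by a series $\Phi+\sum_{j\ge2}a_j\Phi^j$ containing no $u^j$ with $j\ge2$. This multiplies $d\Phi\wedge\omega$ by $1+O(2)$. The recursion for (2) then shows that $\Phi-F=O(2m+2)$ and $g_1=\dots=g_{m-1}=0$. By (1), the difference $\Phi-F$ does not contribute to the coefficient of $u^{m+1}$.

For (ii), comparison of linear parts gives $h(0)\psi^*u=u+O(3)$. Apply (i) to $\omega'$ and $\Phi=h(0)\psi^*F$. ∎

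**Lemma 2.** *Let $\omega=du+O(2)$ be a holomorphic germ of order at least $m\ge1$.*

*(i) After a change of coordinates tangent to the identity and multiplication by a unit equal to $1$ at the origin, we have $\omega=du+O(2m+1)$.*

*(ii) In these coordinates, let $\omega_1=O(2m-1)$ satisfy $\omega\wedge\omega_1=d\omega$, and let $\epsilon^2=0$. If $m\ge2$, the focal values of $\omega+\epsilon\omega_1$ with indices below $m-1$ vanish, and*
$$g_{m-1}(\omega+\epsilon\omega_1)=(m+1)\,g_m(\omega)\,\epsilon.\tag{3}$$
*If $m=1$, then $d\omega_1(0)=2g_1(\omega)\,dx\wedge dy$.*

**Proof.** (i) Apply the Morse lemma to the Taylor polynomial of $F$ of degree $2m+1$. In the new coordinates $du\wedge\omega=O(2m+2)$. By division, $\omega=h\,du+O(2m+1)$ with $h(0)=1$.

(ii) Write $\omega=du+\sum x^iy^j(a_{ij}dx+b_{ij}dy)$. Lemma 1 with $\Phi=u$ gives $g_m=b_{m+1,m}-a_{m,m+1}$. The coefficient of $u^m dx\wedge dy$ in $d\omega$ is therefore $(m+1)g_m$. Also
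$$du\wedge(\omega+\epsilon\omega_1)=\epsilon\,d\omega+O(2m+2).$$
For $m\ge2$, Lemma 1 now gives the assertion. For $m=1$, the coefficient of $u\,dx\wedge dy$ in $du\wedge\omega_1$ equals the coefficient of $dx\wedge dy$ in $d\omega_1(0)$. ∎

We now pass to $X=\mathbf{CP}^2$. A common factor of $\xi_1$ and $\xi_2$ does not vanish at a neutral point, so we may divide it out. Then $\omega$ extends to an element of
$$E=H^0(X,\Omega^1(d+2)),\qquad d\le n,$$
with a finite zero scheme $Z$. We may assume that $d\ge1$, since for $d=0$ the only singular point is radial. The space $E$ has dimension $(d+1)(d+3)$. In the affine chart, its elements have coefficients of degree at most $d+1$.

For any $\omega\in E$ with finitely many zeros there is an exact sequence
$$0\longrightarrow T_\omega\longrightarrow T_X\stackrel{\omega}{\longrightarrow}\mathcal N\longrightarrow0,\qquad T_\omega\cong\mathcal O(1-d),\quad \mathcal N=\mathcal I_Z(d+2).\tag{4}$$
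Let $\kappa$ be the dimension of the space of polynomials of degree at most $d-4$, so that $\kappa=0$ for $d\le3$. Since $H^1(T_X)=H^2(T_X)=0$, Serre duality gives
$$\dim H^1(X,\mathcal N)=\dim H^2(X,\mathcal O(1-d))=\kappa.\tag{5}$$
Call a finite set of points *independent* if it imposes independent conditions on polynomials of degree at most $d-4$.

**Lemma 3.** *Let $S_0$ be an independent set of nondegenerate zeros of $\omega$. If $f\in H^0(\mathcal O(d+2))$ vanishes on the scheme $Z\setminus S_0$, then it vanishes on $S_0$.*

**Proof.** For $p\in S_0$, choose $Q\in H^0(\mathcal O(d-4))$ vanishing on $S_0\setminus\{p\}$ but not at $p$. Apply Proposition 2 to $\mathcal E=\Omega^1(d+2)$ and the section $fQ$ of $K_X\otimes\det\mathcal E=\mathcal O(2d-2)$. ∎

**Definition 2.** Let $A$ be a finite-dimensional local $\mathbf C$-algebra with maximal ideal $\mathfrak m_A$. Consider the sheaves of groups
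$$G_A=\exp(T_X\otimes\mathfrak m_A),\qquad H_A=\exp(T_\omega\otimes\mathfrak m_A)$$
in the analytic topology. Thus $G_A$ consists of the local automorphisms of $X$ over $A$ that reduce to the identity. Elements of $H_A$ preserve $\omega$ up to a unit. A section $q$ of the sheaf of cosets $G_A/H_A$ therefore defines an invertible subsheaf $\mathcal L(q)\subset\Omega^1\otimes A$. Where $q=\gamma H_A$, it is generated by $(\gamma^{-1})^*\omega$.

**Lemma 4.** *Let $2\le L\le M$ and $A=\mathbf C[s]/(s^L)$. Suppose that, in local coordinates at $p$ and up to a unit, $\omega=du+O(2M+1)$. Then there is a germ*
$$\omega_s=\omega+s\omega_1+\dots+s^{L-1}\omega_{L-1},\qquad \omega_l=O(2M+1-2l),\qquad\omega\wedge\omega_1=d\omega,$$
*and a section $q_p$ of $G_A/H_A$ on a punctured neighborhood of $p$, such that $\omega_s$ generates $\mathcal L(q_p)$. Moreover, $g_m(\omega_s)=0$ for $m\le M-L$.*

**Proof.** We solve
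$$\omega_s\wedge\partial_s\omega_s=d\omega_s\pmod{s^{L-1}},\tag{6}$$
where $d$ acts on $x,y$ only. With $\omega_0=\omega$, the coefficient of $s^l$ in (6) reads
$$(l+1)\,\omega\wedge\omega_{l+1}=d\omega_l-\sum_{a+b=l+1,\ a,b\ge1}b\,\omega_a\wedge\omega_b.$$
By induction the right side is $O(2M-2l)$, and division gives $\omega_{l+1}=O(2M-2l-1)$. Thus $\omega_s=du+O(2M-2L+3)$, and Lemma 1 gives the assertion on focal values.

Near a point different from $p$, choose a vector field $Y_s$ with $\omega_s(Y_s)=1$. Contracting (6) with $Y_s$ shows that $\partial_s\omega_s-\mathrm{Lie}_{Y_s}\omega_s$ is a multiple of $\omega_s$ modulo $s^{L-1}$. Let $\sigma\in G_A$ be the flow of the time-dependent field $-Y_s$, taken modulo $s^L$. Then $\sigma^*\omega_s$ is a unit multiple of $\omega$.

For another choice $Y'_s$, the map $\sigma^{-1}\sigma'$ is the flow of $\sigma^*(Y_s-Y_s')$. This field is annihilated by $\omega$, so its flow belongs to $H_A$. Hence the cosets $\sigma H_A$ glue to a section $q_p$. ∎

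**Definition 3.** Let $S=\{p_1,\dots,p_k\}$ be a set of neutral points. At each of them fix the data of Lemma 4, with the same $L$. Let $\mathfrak m$ be the maximal ideal of $R=\mathbf C[[s_1,\dots,s_k]]$, and let $A=R/J$ with $\mathfrak m^L\subset J\subset\mathfrak m$. Write $q_i$ for $q_{p_i}$ with $s=s_i$.

An *unfolding over $A$* is a section $q$ of $G_A/H_A$ on $X\setminus S$ that, near each $p_i$, has the form $\gamma_iq_i$ for some germ $\gamma_i$ of $G_A$ at $p_i$.

**Lemma 5.** *(i) There are $o_1,\dots,o_\kappa\in\mathfrak m$ such that an unfolding exists over*
$$A=R/\big((o_1,\dots,o_\kappa)+\mathfrak m^L\big).\tag{7}$$

*(ii) An unfolding over $A$ gives a form $\omega_A\in E\otimes A$ reducing to $\omega$, such that $\gamma_i^*\omega_A$ is a unit multiple of $\omega_{s_i}$ near each $p_i$.*

**Proof.** (i) An unfolding exists for $J=\mathfrak m$. Choose a minimal ideal $J\supset\mathfrak m^L$ for which an unfolding $q$ exists over $A=R/J$. Put
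$$J'=\mathfrak mJ+\mathfrak m^L,\qquad A'=R/J',\qquad K=J/J'.$$
The maps of sheaves $G_{A'}\to G_A$ and $H_{A'}\to H_A$ are surjective. Their kernels are the central subgroups $T_X\otimes K$ and $T_\omega\otimes K$. Hence $q$ lifts locally to $A'$, and two lifts differ by a unique section of $\mathcal N\otimes K$.

Choose a sufficiently fine open cover $\{U_\alpha\}$ of $X$ in which each $p_i$ belongs to only one set. Choose lifts $q'_\alpha$ on $U_\alpha\setminus S$. If $p_i\in U_\alpha$, take $q'_\alpha=\gamma_i'q_i$, where $\gamma_i'$ lifts $\gamma_i$. The overlaps of distinct sets avoid $S$, so the differences of the lifts define a class in $H^1(X,\mathcal N)\otimes K$. By (5), this class has $\kappa$ components in $K$. Represent them by $o_1,\dots,o_\kappa\in J$.

Over $A'/(o_1,\dots,o_\kappa)$ the cocycle is a coboundary, so the lifts can be corrected to agree. The correction near $p_i$ is the image of a holomorphic vector field, by (4). It therefore preserves the form required in Definition 3. We obtain an unfolding over $R/(J'+(o_1,\dots,o_\kappa))$. Minimality gives $J=J'+(o_1,\dots,o_\kappa)$, and Nakayama's lemma gives (7).

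(ii) Extend $\mathcal L(q)$ across $p_i$ by the generator $(\gamma_i^{-1})^*\omega_{s_i}$. The resulting invertible sheaf is a deformation of $\mathcal O(-d-2)$. This deformation is trivial because $H^1(X,\mathcal O)=0$. The inclusion of the sheaf in $\Omega^1\otimes A$ is the required $\omega_A$. ∎

**Proof of Theorem 1.** Choose a maximal independent set $p_1,\dots,p_r$ of centers of $\xi$. The polynomials of degree at most $d-4$ that vanish at all the centers form a space of dimension $\kappa-r$. Put $k=\kappa+1$. Since $d\le n$, it suffices to exclude the existence of distinct weak foci $p_{r+1},\dots,p_k$, all of order greater than $B(n)$. Suppose that they exist.

Consider the space $\mathbf C^N$ of tuples $\lambda=(\theta,\phi_1,\dots,\phi_k)$, where $\theta\in E$ and the $\phi_i:\mathbf C^2\to\mathbf C^2$ are affine maps. Here
$$N=(d+1)(d+3)+6k<4n^2.$$
Put $g_{i,m}(\lambda)=g_m(\phi_i^*\theta)$. Let $I_j$ be the ideal generated by the equations
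$$\phi_i^*\theta=du+O(2),\qquad g_{i,m}=0\qquad(1\le i\le k,\ 1\le m<j),$$
and let $V_j$ be its zero set. The first equations force the $\phi_i$ to be invertible. The coefficients of $\phi_i^*\theta$ have degree at most $d+3$ in $\lambda$, so $I_j$ has generators of degree at most $2(n+3)j$. The form $\omega$, with suitable affine charts at the $p_i$, gives a point $\lambda_0\in V_{B(n)}$.

Let $j\ge2$ and $D=(2(n+3)j)^N$. We claim that
$$\text{no irreducible component of }V_j\text{ through }\lambda_0\text{ is contained in }V_{j+D}.\tag{8}$$

Suppose that $W$ is such a component, and let $I_W$ be its prime ideal. The length of the scheme defined by $I_j$ at the generic point of $W$ is at most $D$. Indeed, $W$ is a component of the zero set of $\operatorname{codim}W$ generic linear combinations of the generators, and Bézout's theorem applies to these. Consequently
$$I_W^D\subset I_j\tag{9}$$
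in the local ring at a general point of $W$.

For $i>r$, let $m_i$ be the least $m$ such that $g_{i,m}\notin I_W$. It is finite because $\lambda_0\in W$, and $m_i\ge j+D$. Choose a general point $\lambda=(\theta,\phi_1,\dots,\phi_k)$ of $W$. Then (9) holds at $\lambda$, and $g_{i,m_i}(\lambda)\neq0$ for $i>r$. In addition, $\theta$ has finitely many zeros in $X$, the points $\phi_i(0)$ are distinct, and the first $r$ of them are independent. These last three conditions are Zariski open and hold at $\lambda_0$.

Apply Lemmas 2(i) and 4 to $\theta$ at the points $\phi_i(0)$, starting from the charts $\phi_i$. Take $L=D+1$, with $M=j+D$ for $i\le r$ and $M=m_i$ for $i>r$. All the local forms $\theta_{s_i}$ have $g_m=0$ for $m<j$. Lemma 5 gives an algebra $A$ of the form (7) and a form $\theta_A\in E\otimes A$.

The maps $\phi_i$ also lift to $A$. To lift $\phi_i$, take the affine part of the chart in which $\theta_A$ is a unit multiple of $\theta_{s_i}$, and rescale one coordinate to make the linear part of the form equal to $du$. By Lemma 1, we obtain an $A$-valued point of the scheme defined by $I_j$ that reduces to $\lambda$. Let $\mathfrak a\subset\mathfrak m_A$ be the ideal generated by the values of the elements of $I_W$ at this point. By (9), $\mathfrak a^D=0$.

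We show that $\mathfrak a=\mathfrak m_A$. Otherwise there is a surjection
$$A/\mathfrak a\to\mathbf C[\epsilon]/(\epsilon^2),\qquad s_i\mapsto c_i\epsilon,\qquad (c_1,\dots,c_k)\ne0.$$
Over the dual numbers, $G/H$ is the sheaf $\mathcal N$ of (4) for $\theta$. The induced unfolding is thus a section $f$ of $\mathcal N$ outside the marked points. Near $\phi_i(0)$, the construction in Lemma 4 shows that $f$ is a unit multiple of $\theta(v_i)-c_i$, where $v_i$ is a holomorphic vector field. Hence $f$ extends to a section of $\mathcal O(d+2)$ that vanishes at $\phi_i(0)$ exactly when $c_i=0$.

By Lemma 3, $c_i\ne0$ for some $i>r$. Then (3) and Lemma 1 show that $g_{i,m_i-1}$ has a nonzero image in $\mathbf C[\epsilon]/(\epsilon^2)$. This is impossible, since $g_{i,m_i-1}\in I_W$.

Thus $\mathfrak m_A^D=0$, that is,
$$\mathfrak m^D\subset(o_1,\dots,o_\kappa)+\mathfrak m^{D+1}.$$
By Nakayama's lemma, $\mathfrak m^D\subset(o_1,\dots,o_\kappa)$. This contradicts Krull's height theorem, because $\dim R=\kappa+1$. The claim (8) follows.

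Finally, put $j_0=2$, $a_l=2(n+3)j_l$ and $j_{l+1}=j_l+a_l^N$. Then $a_0=4n+12$ and $a_{l+1}\le a_l^{N+1}$, so
$$j_{N+1}\le(4n+12)^{(N+1)^{N+1}}\le B(n).$$
Hence $\lambda_0$ belongs to all the sets $V_{j_0},\dots,V_{j_{N+1}}$. By (8), their dimensions at $\lambda_0$ strictly decrease. This is impossible in $\mathbf C^N$. ∎

When the other points supply a full independent set, the unfolding can be replaced by a trajectory of a polynomial vector field in the space of coefficients. This gives a singly exponential bound.

**Theorem 2.** *There is an effectively computable absolute constant $C$ with the following property. Let $\xi$ have degree at most $n\ge3$, and let $p$ be a neutral point of order at least $n^{Cn^2}$. Suppose that no nonzero polynomial of degree at most $n-4$ vanishes at all the other neutral points of order at least $n^{Cn^2}$. Then $p$ is a center.*

We use the following extension of (6), in which $f_s$ is a holomorphic function:
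$$\omega_s\wedge\partial_s\omega_s=f_s\,d\omega_s-df_s\wedge\omega_s.\tag{10}$$
It is preserved when $\omega_s$ and $f_s$ are multiplied by the same unit. For a vector field $Y$ we have
$$\omega\wedge\mathrm{Lie}_Y\omega=\omega(Y)\,d\omega-d(\omega(Y))\wedge\omega.\tag{11}$$
Hence (10) is also preserved by a change of coordinates depending on $s$. If this change has velocity $Y$, then $f_s$ is replaced by $f_s+\omega_s(Y)$.

**Lemma 6.** *Let $\omega_s$ be a holomorphic family of germs such that $\omega_0$ has a neutral point of order at least $M$. Suppose that (10) holds modulo $s^l$, where $0\le l<M$. After a change of coordinates and multiplication by a unit, both depending on $s$, we have*
$$\omega_s=du+O(2M-2l+1)\pmod{s^{l+1}}.$$

**Proof.** The case $l=0$ is Lemma 2(i). Let $l\ge1$ and $\nu=2M-2l+3$. By induction we may write $\omega_s=du+\eta_s+s^l\theta$ modulo $s^{l+1}$, where $\eta_s=O(\nu)$ has degree less than $l$ in $s$. Let $f_{l-1}$ denote the coefficient of $s^{l-1}$ in $f_s$. The coefficient of $s^{l-1}$ in (10) gives
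$$du\wedge(l\theta-df_{l-1})=O(\nu-1).$$
By division, $\theta=d\chi+h\,du+O(\nu-2)$ with $\chi(0)=0$. Write $\chi=du(Y)$. Pull back by $\exp(-s^lY)$ and multiply by $1-s^lh$. This removes $s^l(d\chi+h\,du)$ and introduces only terms that are $O(\nu-1)$. ∎

**Proof of Theorem 2.** Put $M=n^{Cn^2}$, with $C$ an integer to be chosen. Choose an independent set $p_1,\dots,p_\kappa$ of neutral points of order at least $M$, all different from $p$. Put $k=\kappa+1$, $p_k=p$ and $S=\{p_1,\dots,p_k\}$.

Let $(\omega,p_1,\dots,p_k)$ vary in a small neighborhood $U$ of its given value in the variety
$$\{\omega(p_1)=\dots=\omega(p_k)=0\}\subset E\times\mathbf C^{2k}.$$
Define $t_i$ by $d\omega(p_i)=t_i\,dx\wedge dy$. We construct a vector field on $U$ by linear algebra.

First consider the sections $f$ of $\mathcal O(d+2)$ that vanish on $Z\setminus S$. Modulo $H^0(\mathcal N)$, they form the kernel of a map $\mathbf C^k\to H^1(\mathcal N)$. This kernel is nonzero by (5), and evaluation at $p_k$ is injective on it by Lemma 3. It therefore has dimension one throughout $U$.

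Choose a linear form $\ell$ such that each projective line $\ell=\ell(p_i)$ meets $Z$ only at $p_i$. By (4), the sections $f$ above are exactly those for which the equation
$$f\prod_{i=1}^k(\ell-\ell(p_i))=\omega(Y),\qquad Y\in H^0(T_X(k)),$$
has a solution. The dimensions of $H^0(\mathcal N)$ and $H^0(T_\omega(k))$ are constant, so this linear system in $(f,Y)$ has constant rank on $U$. Cramer's rule gives a solution with $f(p_k)\ne0$. Its coefficients are rational functions of degree $n^{O(1)}$, regular on $U$ after shrinking $U$.

Next, the points of $S$ admit Lagrange interpolation in degree $d-1$. For $i\le\kappa$, multiply a Lagrange polynomial of degree at most $d-4$ for $p_1,\dots,p_\kappa$ by an affine function equal to $1$ at $p_i$ and $0$ at $p_k$. For $i=k$, subtract the sum of these products from $1$. We obtain a polynomial $Q$ of degree at most $d-1$ with $Q(p_i)=t_i$. It is linear in the $t_i$, with coefficients that are rational of degree $n^{O(1)}$ and regular on $U$.

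Now consider the equation for $\dot\omega\in E$
$$\omega\wedge\dot\omega=f\,d\omega-df\wedge\omega-fQ\,dx\wedge dy.\tag{12}$$
Its right side is a global section of $\Omega^2(2d+4)=\mathcal O(2d+1)$. It vanishes on $S$ by the choice of $Q$. It vanishes on $Z\setminus S$ by (11), since $f$ is locally of the form $\omega(Y)$ there. The Koszul sequence of $\omega$ shows that $\dot\omega\mapsto\omega\wedge\dot\omega$ maps $E$ onto $H^0(\mathcal I_Z(2d+1))$, with kernel $\mathbf C\omega$. Hence (12) also has a regular rational solution of degree $n^{O(1)}$.

Define $\dot p_i$ by differentiating $\omega(p_i)=0$, which is possible because $p_i$ is nondegenerate. Multiply $f$, $\dot\omega$ and the $\dot p_i$ by a common denominator that is nonzero on $U$. We get a polynomial vector field of degree $n^{O(1)}$, tangent to $U$, in a space of dimension $O(n^2)$. Let $s$ be the time along its trajectory through the given point.

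We have $t_i(0)=0$. Suppose that all the $t_i(s)$ are divisible by $s^l$, where $1\le l<M$. Then (12) gives (10) modulo $s^l$. By Lemma 6, applied at each $p_i$, all the $t_i(s)$ are divisible by $s^{l+1}$. Thus they are divisible by $s^M$. For sufficiently large $C$, Proposition 1 shows that they vanish identically. The same is evident if the trajectory is constant. Hence $p_k(s)$ remains neutral, and (10) holds exactly.

Suppose that $p$ is not a center. Compute the focal values $g_m(s)$ at $p_k(s)$ in charts holomorphic in $s$. Let $m$ be the least index with $g_m(s)\not\equiv0$, and choose a small $s_0$ with $g_m(s_0)\neq0$. Put $\omega_{s_0}$ in the form of Lemma 2(i). By (11), a change of coordinates depending on $s$ makes $f_{s_0}$ a constant $c\ne0$. Equation (10) and division then show that the family, to first order at $s_0$, is equivalent to $\omega_{s_0}+c\epsilon\omega_1$, with $\omega_1$ as in Lemma 2(ii). For $m\ge2$, that lemma contradicts $g_{m-1}(s)\equiv0$. For $m=1$, it contradicts the neutrality of $p_k(s)$. ∎

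**Theorem 3.** *Let $\xi$ have degree at most $n\ge4$, and let $p$ be a neutral point whose first $B(n)$ focal values vanish. Then $p$ is a center in each of the following cases.*

*(i) We have $n=4$, and the first $B(4)$ focal values also vanish at another neutral point.*

*(ii) The orbit of $p$ under the affine transformations preserving $\xi$ up to a constant factor has more than $(n-2)(n-3)/2$ points.*

*(iii) The coefficients of $\xi$ lie in a number field $K$, and $p$ has degree greater than $(n-2)(n-3)/2$ over $K$.*

**Proof.** In (i), Theorem 1 shows that one of the two points is a center. No nonzero constant vanishes there, so the same theorem shows that the other point is a center too. In (ii) and (iii), the images or the conjugates of $p$ are neutral points of the same order as $p$. By Theorem 1, this order cannot be finite. ∎

**Remark.** For $d\ge4$ a single point is an independent set. By Lemma 3, the local unfolding at one point then fails to extend to the projective plane even to first order. Removing the exceptions in Theorem 1 therefore requires a different idea.
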